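\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\C{{\bf C}}\def\F{{\bf F}}
\def\O{{\mathscr O}}\def\Sc{{\mathscr S}}\def\N{{\mathfrak N}}
\def\M{{\bf M}}\def\D{{\bf D}}\def\cD{{\mathscr D}}\def\G{{\mathscr G}}
\def\one{{\bf 1}}\def\Gm{{\bf G}_m}\def\Kbar{{\overline K}}
\def\Vbar{{\overline V}}\def\Sbar{\overline S{}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\title{Iterated integrals over an arbitrary non-archimedean field}
\author{Claude}
\date{Autonomous unpublished manuscript}

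\begin{document}
\begin{abstract}
Let $K$ be a complete non-archimedean field of characteristic~$0$.
We show that the structure sheaf of a smooth $K$-analytic space can be
enlarged, functorially and without creating constants, so that closed
$1$-forms have local primitives. For closed subfields of $\C_p$ this is a
theorem of Berkovich, which rests on Frobenius. We replace Frobenius by a
multiplicative splitting of the weight filtration on de Rham cohomology.
As a result, unipotent connections have a parallel transport along paths.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $K$ be a field of characteristic~$0$, complete for a nontrivial
non-archimedean absolute value, and let $X$ be a
smooth\footnote{In the sense of Berkovich, hence without boundary. All spaces
are separated.} $K$-analytic space. A closed $1$-form on $X$ has a primitive
near each rigid point, but in general not near the other points, so that
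nothing ties the constants of integration together. Berkovich~\cite{Be13}
asks whether such a form can nevertheless be integrated along a path. His
book~\cite{Be07} gives a positive answer, iterated integrals included, when
$K$ is a closed subfield of~$\C_p$. We remove this restriction.

Let $\N_X$ be the \'etale sheaf $U\mapsto\prod_y\O_{U,y}$, where $y$ runs
through the rigid points of $U$. It contains $\O_X$ and carries a differential~$d$.

\begin{theo}\label{main}
One can attach to every smooth $K$-analytic space $X$ an increasing sequence of
\'etale $\O_X$-submodules $\Sc^n_X\subset\N_X$, $n\geq0$, with union $\Sc_X$, so that:

{\rm (a)} $\Sc_X^0=\O_X$, $\Sc_X^m\cdot\Sc_X^n\subset\Sc_X^{m+n}$ and
$d\Sc^n_X\subset\Sc^n_X\otimes\Omega^1_X$.

{\rm (b)} $d$ has the same kernel on $\Sc_X$ as on $\O_X$.

{\rm (c)} Every closed section of $\Sc^n_X\otimes\Omega^1_X$ has, locally, a
primitive in $\Sc_X^{n+1}$.

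{\rm (d)} These primitives generate the $\O_X$-module $\Sc_X^{n+1}$.

{\rm (e)} Pull-back by any morphism $X'\to X$ sends $\Sc^n_X$ to $\Sc^n_{X'}$.

{\rm (f)} A section of $\Sc_X$ over a connected $U$ is analytic in a
neighbourhood of each rigid point, and is determined by its germ at any one of them.
\end{theo}

\begin{coro}\label{paths}
Suppose that $K$ is algebraically closed. To every locally unipotent integrable
connection $E$ on $X$, and every path $\gamma$ in $|X|$ from $a\in X(K)$ to
$b\in X(K)$, one can attach an isomorphism $T_\gamma:E_a\to E_b$ which depends
only on the homotopy class of $\gamma$ and is compatible with composition of
paths, horizontal maps, tensor products and pull-backs.
\end{coro}

The theory of iterated integrals goes back to Coleman~\cite{Co} and
Coleman--de Shalit~\cite{CdS} for curves. It was extended by Besser~\cite{Bes}
to varieties with good reduction, by Vologodsky~\cite{Vo} to algebraic
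varieties over a $p$-adic field, and by Berkovich to analytic spaces
(see also~\cite{KL}). In all these works the constants are fixed by a linear
Frobenius operator, which comes from the fact that the special fibre is defined
over a finite field. This is not available over $\C((t))$, nor over the
completed residue field of the Gauss point of the $p$-adic line.

What the argument really needs from Frobenius is the decomposition by weights that
it provides. We show that the weight filtration on the de Rham cohomology of
rigid analytic motives is exact over any $K$ (prop.\,\ref{exact}), and deduce
that it has a splitting which is functorial and multiplicative
(th.\,\ref{split}). Paths of weight~$0$ then take the place of
Frobenius-invariant paths (prop.\,\ref{local}), and th.\,\ref{main} follows
in~\S\,\ref{sheaves}. Property~(c) does not extend to forms of degree~$2$
(prop.\,\ref{two}).

\begin{rema}
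The sheaves $\Sc_X$ depend on the splitting, which is chosen once for all $X$.
For $K\subset\C_p$, Berkovich proves more: the branch of the logarithm can be
prescribed and determines the theory, and his functions are analytic near a set
of points larger than that of rigid points. We make no such claims for general~$K$.
\end{rema}

\section{The weight filtration on de Rham cohomology}
We write $\Kbar$ for an algebraic closure of $K$, $G_K$ for its Galois group,
$C$ for its completion and $\kappa$ for the residue field of~$C$.
``Monoidal'' means symmetric monoidal.

\subsection{Rigid analytic motives}
\subsubsection{The de Rham realization}\label{real}
If $L$ is $C$ or a finite extension of $K$, let $\M(L)$ be the stable
$\infty$-category of \'etale rigid analytic motives over $L$, with
coefficients\footnote{Coefficients in $K$, rather than $\Q$, are needed for
lemma~\ref{inj}.} in~$K$. A superscript $c$ denotes compact objects. We use the
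following known facts.

$\bullet$ $\M(L)$ is compactly generated, its compact objects are its dualizable
objects, and the motive $M(V)$ of a smooth quasi-compact $V$ is compact.
Moreover $\M(C)^c=\varinjlim_{[L:K]<\infty}\M(L)^c$
(\cite[\S\,2.5]{Ay15}, \cite[\S\S\,2.4, 2.8]{AGV}).
We put $h(V):=M(V)^\vee$; this is a commutative algebra in $\M(L)$.

$\bullet$ The effective category $\M^{\rm eff}(K)$ is compactly generated by the
motives of those $V$ for which $V_C$ is the generic fibre of a smooth
quasi-compact formal $\O_C$-scheme (\cite[th.\,2.5.34]{Ay15}; see also~\cite{Ve19}).

$\bullet$ These categories do not change if rigid varieties are replaced by the
dagger varieties of~\cite{GK}, and overconvergent de Rham cohomology is a Weil
cohomology theory (\cite{Ve18}, \cite{Ay23}). It thus defines a $K$-linear
monoidal functor $R_L:\M(L)\to D(L)$, commuting with colimits, together with an
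equivalence of commutative algebras
$$R_L(h(V))\simeq\Omega^\bullet(V)$$
which is functorial in the smooth dagger affinoid $V$. Extension of scalars gives
$R_K(M)\otimes_KC\simeq R_C(M_C)$.

\smallskip
We write $H^j(M)$ for the cohomology of the realization of $M$, and
$H(M)=\oplus_jH^j(M)$. It has finite dimension if $M$ is compact.

\subsubsection{Motives of the special fibre}
If $T$ is a scheme, let $\D(T)$ be the category of \'etale motives over $T$ with
coefficients in~$K$. If $T$ is the reduced special fibre of a formal scheme
$\mathfrak T$, there is a monoidal functor $\xi$ from $\D(T)$ to rigid motives
over $\mathfrak T_\eta$. It commutes with colimits and base change, and sends the
motive of the special fibre of a smooth formal $\mathfrak T$-scheme to that of its
generic fibre~\cite[\S\,3.1]{AGV}. In particular we have $\xi:\D(\kappa)\to\M(C)$.
Let $\chi$ be its right adjoint, and let $R_0:=R_C\circ\xi$.

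\begin{prop}\label{agv}
{\rm (Ayoub--Gallauer--Vezzani \cite[\S\S\,3.3, 3.7, 3.8]{AGV})}
The functor $\chi$ identifies $\M(C)$ with the category of modules in
$\D(\kappa)$ over the commutative algebra $\Lambda:=\chi\one$, and $\xi$ with
$-\otimes\Lambda$. Moreover
$\Lambda\simeq\Sym(\Gamma\otimes\one(-1)[-1])$, where
$\Gamma=|C^\times|\otimes_\Z K$.
\end{prop}

\begin{lemm}\label{psi}
There is an exact functor $\Psi:\M(C)^c\to\D(\kappa)^c$ such that
$\Psi\circ\xi\simeq{\rm id}$ and $R_0\circ\Psi\simeq R_C$.
\end{lemm}
\begin{proof}
(Compare~\cite{BGV}.) Put $\Psi(M)=\chi M\otimes_\Lambda\one$, using the
augmentation of the symmetric algebra. Then $\Psi\xi\simeq{\rm id}$, and so
$\Psi$ preserves compact objects. The natural map
$\xi\chi M\otimes_{\xi\Lambda}\one\to M$ is an equivalence for $M$ in the image
of $\xi$, hence for all~$M$. Therefore $R_C(M)$ and $R_0(\Psi M)$ are both of the
form $R_0(\chi M)\otimes_{R_0(\Lambda)}C$, for two augmentations of
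$R_0(\Lambda)$. These are homotopic, because $R_0(\Lambda)$ is the free
commutative algebra on a vector space placed in degree~$1$.
\end{proof}

\subsection{Weights}\label{weights}
An object of $\D(\kappa)$ is {\it pure} if it is a direct summand of a finite sum
of objects $h(Y)(m)[2m]$, with $Y$ smooth and projective. An object of $\M(C)$ is
{\it pure} if it is a direct summand of $\xi P$, with $P$ pure.

Let $\cD$ be $\D(\kappa)^c$ or $\M(C)^c$. Pure objects are stable under
$\otimes$, they generate $\cD$, and they satisfy $\Hom(P,Q[i])=0$ for $i>0$.
For $\D(\kappa)^c$, see~\cite{He}. The case of $\M(C)^c$ follows, since by
prop.\,\ref{agv}
$$\Hom(\xi P,\xi Q[i])=\bigoplus\nolimits_{r\geq0}
{\textstyle\bigwedge^r}\Gamma\otimes\Hom\big(P,(Q(-r)[-2r])[i+r]\big).$$
Let $\cD_{\leq n}$ (resp.~$\cD_{>n}$) consist of the successive extensions of
objects $P[i]$, with $P$ pure and $i\leq n$ (resp.~$i>n$). By a theorem of
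Bondarko~\cite[\S\,4.3]{Bo}, we get a bounded weight
structure\footnote{On rigid motives, it is due to
Binda--Gallauer--Vezzani~\cite{BGV}; see also Cao~\cite{Cao}.}.
This means that $\Hom(\cD_{\leq n},\cD_{>n})=0$, and that every $M$ lies in
$\cD_{\leq n}\cap\cD_{>-n}$ for $n\gg0$ and sits, for each $n$, in a triangle
\begin{equation}\label{tri}
M_{\leq n}\to M\to M_{>n},\qquad M_{\leq n}\in\cD_{\leq n},\quad M_{>n}\in\cD_{>n}.
\end{equation}
If $Y$ is any smooth $\kappa$-variety, then $h(Y)\in\cD_{>-1}$ (see~\cite{He}).

Using the realization $R_0$ or $R_C$, we set
$$W_nH^0(M):={\rm Im}\big(H^0(M_{\leq n})\to H^0(M)\big),\qquad
W_nH^j(M):=W_nH^0(M[j]).$$
Every map to $M$ from an object of $\cD_{\leq n}$ factors through $M_{\leq n}$.
So $W$ is a finite increasing filtration, independent of the choices and
functorial in~$M$. If $P$ is pure, then $\gr_nH^j(P)=0$ for $n\neq j$.

\subsection{Exactness}
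\begin{prop}\label{exact}
The functors $W_nH^0$ on $\M(C)^c$ take triangles to exact sequences.
\end{prop}
\begin{proof}
The functor $\Psi$ preserves pure objects, hence the triangles~(\ref{tri}). By
lemma~\ref{psi}, it suffices to prove the statement for $\D(\kappa)^c$.

Let $M'\to M\to M''$ be a triangle, and choose triangles~(\ref{tri}) for $M'$
and~$M$. Write $\rk(u)$ for the rank of $H^0(u)$. We have to show that
\begin{equation}\label{rank}
\rk(M'_{\leq n}\to M)+\rk(M_{\leq n}\to M'')=\rk(M_{\leq n}\to M).
\end{equation}
Let $\Delta$ be the finite diagram formed by these three triangles, and by the
triangles and direct summands which build $M'_{\leq n},M'_{>n},M_{\leq n},M_{>n}$
out of shifts of finitely many objects $P=h(Y)(m)[2m]$. By continuity of
compact motives~\cite{CD}, $\Delta$ is defined over a finitely generated subring
of~$\kappa$.

Say that {\it $\Delta$ has a Frobenius} if it is defined over a subfield
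$k\subset\kappa$ with the following property: for some field $C'\supset C$, the
functor $N\mapsto H^0(N_\kappa)\otimes_CC'$ on $\D(k)^c$ has a natural
endomorphism $\theta$ whose eigenvalues on each $P[i]$ occurring in $\Delta$ are
Weil $q$-numbers of weight $i$, for a fixed~$q$.

In that case (\ref{rank}) holds. Indeed, $\theta$ has weights $\leq n$ on
$H^0(M_{\leq n})$ and weights $>n$ on $H^0(M_{>n})$. So, after extension to $C'$,
$W_nH^0(M)$ is the sum of the generalized eigenspaces of weight $\leq n$. The same
is true for $M'$, and passing to these sums preserves the exactness of
$H^0(M')\to H^0(M)\to H^0(M'')$.

\smallskip
$\bullet$ {\it Suppose that $\kappa$ has characteristic~$0$.} Choose a field of
representatives $\kappa\subset\O_C$. If $Y$ is smooth over $\kappa$, the generic
fibre of the completion of $Y\otimes_\kappa\O_C$ is a domain in $Y_C^{\rm an}$.
Restriction of forms to this domain gives a morphism of Weil cohomology theories
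from $R\Gamma_{\rm dR}(-/\kappa)\otimes_\kappa C$ to $R_0\circ h$. It is an
equivalence on smooth projective varieties by GAGA, hence an equivalence.

Take $k$ finitely generated, and choose embeddings $k\subset\C$ and
$\Q_\ell\subset\C$. Let $C'$ be a field receiving $C\otimes_k\C$. The de
Rham--Betti and Betti--\'etale comparisons are equivalences of realization
functors~\cite{Ay23}. They identify $R_0\otimes C'$, on $\D(k)^c$, with the
$K$-linear extension of the $\ell$-adic realization tensored with~$C'$. Hence
${\rm Gal}(\overline k/k)$ acts on this functor. Take for $\theta$ a geometric
Frobenius element at a closed point of a model of $k$ over which all the $Y$ have
good reduction. By the Weil conjectures, $\Delta$ has a Frobenius.

\smallskip
$\bullet$ {\it Suppose that $\Delta$ is defined over a finite field $\F_q$.} The
$q$-Frobenius morphisms of varieties define a monoidal automorphism of the
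identity functor of $\D(\F_q)$. On this category $R_0$ is rigid cohomology with
scalars extended to~$C$ (see~\cite{Ve18}). By Katz--Messing~\cite{KM}, the
eigenvalues of Frobenius on $H^j_{\rm rig}(Y)$ have weight~$j$. So $\Delta$ has a
Frobenius.

\smallskip
$\bullet$ {\it Suppose only that $\kappa$ has characteristic $p$.} We reduce to
the previous case. The diagram $\Delta$ spreads out to a diagram $\Delta_T$ over a
smooth connected affine $\overline\F_p$-scheme $T$, the $Y$ being smooth and
projective over~$T$. All its objects lie in the thick subcategory generated by the
$P$. Each $x\in T(\kappa)$ gives a diagram $x^*\Delta_T$ over $\kappa$. One of
these is $\Delta$, and those with $x\in T(\overline\F_p)$ are defined over a finite
field. So it suffices to show that $\rk(x^*u)$ does not depend on $x$, for every
morphism $u$ of this subcategory.

Lift $T_\kappa$ to a smooth affine formal $\O_C$-scheme $\mathfrak T$. The ring
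$B=\O(\mathfrak T_\eta)$ is a domain. By Le Bras--Vezzani~\cite[\S\,4]{LBV},
relative overconvergent de Rham cohomology defines an exact functor from dualizable
rigid motives over $\mathfrak T_\eta$ to perfect complexes of $B$-modules, whose
fibre at each $C$-point is $R_C$. Compose it with $\xi$ and extend $K$-linearly.
Then $u$ gives a morphism $\tilde u$ of perfect complexes such that
$$\tilde u\otimes^L_{B,z}C\simeq R_0(x^*u)
\quad\text{whenever $z\in\mathfrak T(\O_C)$ reduces to $x$.}$$
Choose $f\in B$, $f\neq0$, such that the cohomology modules of the source and target
of $\tilde u$, and the cokernel of $H^0(\tilde u)$, become free over $B[1/f]$. If
$f(z)\neq0$, then $\rk(x^*u)$ is the generic rank of $H^0(\tilde u)$. Now the lifts
of a given $x$ form an open polydisc, on which $f$ cannot vanish identically.
So every $x$ has a lift $z$ with $f(z)\neq0$, which finishes the proof.
\end{proof}

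\begin{coro}\label{overK}
For $M\in\M(K)^c$, the filtration $W$ of $H(M_C)=H(M)\otimes_KC$ comes from a
filtration of $H(M)$. Moreover:

{\rm (i)} $W_nH^j(M)$ is the image of $H^j(u)$ for some morphism $u:N\to M$ of $\M(K)^c$.

{\rm (ii)} The functors $W_nH^j$ take triangles to exact sequences.

{\rm (iii)} The K\"unneth isomorphism induces
$\gr H(M)\otimes\gr H(N)\simeq\gr H(M\otimes N)$.
\end{coro}
\begin{proof}
We may assume $j=0$. The map $(M_C)_{\leq n}\to M_C$ comes from a map $N'\to M_L$
over a finite extension~$L$. By adjunction we get $u:N\to M$, where $N$ is $N'$
viewed over~$K$. Now $N_C$ is a finite sum of Galois conjugates of
$(M_C)_{\leq n}$, so it lies in $\cD_{\leq n}$, and the restriction of $u_C$ to one
of the summands is the original map. Hence $W_nH^0(M_C)$ is the image of
$H^0(u)\otimes C$. This proves the first assertion and~(i).

The other two can be checked over $C$, where (ii) is prop.\,\ref{exact}. The map
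in (iii) exists because $\cD_{\leq m}\otimes\cD_{\leq n}\subset\cD_{\leq m+n}$, and
it is bijective for pure $M$ and $N$. By (ii), both sides take triangles in either
variable to long exact sequences. So it is bijective in general.
\end{proof}

\section{A substitute for Frobenius}
\subsection{How to choose constants of integration?}
Let $x\in K^\times$, $x\neq 1$. The relative cohomology $H^1_{\rm dR}(\Gm,\{1,x\})$
is an extension of a line of weight~$2$ by a line of weight~$0$. If this extension is
split, the class of $dT/T$ has a component of weight~$0$, which is a number
deserving the name $\log x$. For these numbers to satisfy the expected identities,
the splittings must be compatible with all morphisms and with products. The next
theorem provides such splittings.

\begin{theo}\label{split}
There are decompositions $H^j(M)=\oplus_{n\in\Z}H^j(M)_n$, for $M\in\M(K)$, which are
functorial in $M$, compatible with tensor products and shifts, and such that
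$W_nH^j(M)=\oplus_{m\leq n}H^j(M)_m$ for compact~$M$.
\end{theo}

This is an analogue of the splitting of exact $\otimes$-filtrations on Tannakian
categories~\cite[ch.\,IV]{Sa}. For multiplicative splittings of weights in other
settings, with applications to formality, see~\cite{CH,PZ}.

\subsection{Construction of the splitting}
In this subsection, functors are $K$-linear functors from the homotopy category of
$\M(K)^c$ to $K$-vector spaces. We start with a classical property of homological
functors.

\begin{lemm}\label{inj}
A functor $I$ which has finite-dimensional values and takes triangles to exact
sequences is injective in the abelian category of all functors.
\end{lemm}
\begin{proof}
The category of pairs $(N,\lambda)$, with $\lambda\in I(N)^*$, is filtered. Indeed, it
has finite sums, and if $u_1,u_2:(N,\lambda)\to(N',\lambda')$, then $\lambda'$
extends to the cone of $u_1-u_2$. The contravariant functor $I^*$ is the colimit of
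the $\Hom(-,N)$ over this category. For any functor $F$, we get
$$\Hom(F,I)=\Hom(I^*,F^*)=\varprojlim F(N)^*=\big(\varinjlim F(N)\big)^*,$$
which is exact in~$F$.
\end{proof}

By cor.\,\ref{overK}\,(ii), the lemma applies to $W_nH^j$. So $H$ has, for each $n$, a
natural degree-preserving projector $p_n$ with image $W_nH$. It acts on $\gr_mH$ by
$1$ if $m\leq n$ and by $0$ if $m>n$. It has no reason to be compatible with tensor
products.

\begin{proof}[Proof of th.\,\ref{split}]
Let $\mathscr H$ be the quotient of $\oplus_{M,j}H^j(M)^*\otimes H^j(M)$, with $M$
compact, by the relations $u^*\lambda\otimes v=\lambda\otimes uv$ for all
morphisms~$u$. The tensor product makes $\mathscr H$ a commutative algebra (the Koszul
signs on $\lambda$ and $v$ cancel). If $A$ is a commutative $K$-algebra, linear maps
$\mathscr H\to A$ are the natural degree-preserving endomorphisms of $H\otimes A$.
Algebra maps are those compatible with $\otimes$, and these are invertible since all
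objects are dualizable. So $\G=\Spec\mathscr H$ is an affine group scheme acting on
the $H(M)$, and $p_n\in\mathscr H^*$. By cor.\,\ref{overK}\,(i), $\G$ preserves~$W$.

Let $\G_M$ be the image of $\G$ in ${\rm GL}(\gr H(M))$, and let $w$ be the cocharacter
of ${\rm GL}(\gr H(M))$ acting by $t^n$ on $\gr_n$.

\smallskip
$\bullet$ {\it The cocharacter $w$ factors through $\G_M$.} By Chevalley's theorem,
$\G_M$ is the stabilizer of a line $D$ in a finite sum of tensor products of copies of
$\gr H(M)$ and of its dual. By cor.\,\ref{overK}\,(iii), this sum is of the form
$\gr H(N)$, as a graded representation of~$\G$. Being an $\mathscr H$-subcomodule,
$D$ is stable under $\mathscr H^*$, in particular under all the $p_n$. So $D$ is
homogeneous, and $w$ stabilizes it.

\smallskip
$\bullet$ {\it It lifts to $\G$.} We now have $w:\Gm\to\varprojlim_M\G_M$, and this
limit is the quotient of $\G$ by a pro-unipotent group. Pulling back gives an
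extension $\G'$ of $\Gm$ by a pro-unipotent group. Apply Zorn's lemma to the Hopf
ideals of $\O(\G')$ meeting $\O(\Gm)$ trivially: there is a closed subgroup
$\mathscr T\subset\G'$ which is minimal among those mapping onto~$\Gm$.

Let $\mathscr T'$ be an algebraic quotient of $\mathscr T$ through which
$\mathscr T\to\Gm$ factors. It is an extension of $\Gm$ by a unipotent group, so a
maximal torus of $\mathscr T'$ maps isomorphically onto~$\Gm$. By minimality, this
torus is all of $\mathscr T'$. Hence $\mathscr T\simeq\Gm$.

\smallskip
The resulting map $\Gm\to\G$ gives the decompositions for compact $M$. They are
compatible with shifts because $M[1]=M\otimes\one[1]$ and $H(\one[1])$ has
weight~$0$. They extend to all $M$, since $H(M)$ is the filtered colimit of the
$H(N)$ for $N$ compact over~$M$.
\end{proof}

We fix such a splitting for the rest of the paper.

\subsection{The part of weight $0$}
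From now on, {\it affinoid} means smooth dagger affinoid over $K$. We write $|V|$
for the Berkovich space of an affinoid $V$, and
$H^j(V):=H^j(h(V))=H^j(\Omega^\bullet(V))$. The link between weight $0$ and the
topology of $|V_C|$ is due to Berkovich and Vezzani in the $\ell$-adic case
(see~\cite{Ve19}).

\begin{prop}\label{zero}
Let $V$ be an affinoid.

{\rm (i)} $H^j(V)_n=0$ if $n<0$.

{\rm (ii)} Every $x\in|V|$ has an affinoid neighbourhood $V'$ in $V$ such that
$H^1(V)_0\to H^1(V')_0$ is zero.
\end{prop}
\begin{proof}
The presheaf $V\mapsto R\Gamma(|V_C|,C)$, with $C$ discrete, is the \'etale cohomology
of a constant sheaf on $V_C$, and is invariant under product with the
disc~\cite{Ve19}. So it defines a cohomological functor $H_{\rm top}$ on
$\M^{\rm eff}(K)^c$. The inclusion of constants in the de Rham complex of $V_C$,
followed by the projection to weight~$0$, gives a morphism of cohomological functors
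$$\alpha:H^j_{\rm top}(M)\to H^j(M^\vee)_0\otimes_KC.$$

Suppose that $M=M(V)$, where $V_C$ has a smooth formal model with special fibre~$Y$.
The components of $|V_C|$ are contractible~\cite{Be99}, so $H^j_{\rm top}(M)=0$ for
$j\neq0$. Since $h(V_C)=\xi h(Y)$ lies in $\cD_{>-1}$, the weights of $H^j(M^\vee)$ are
$\geq j$. Finally $H^0(M^\vee)\otimes C$ consists of the locally constant functions on
$V_C$, and has weight~$0$. So $\alpha$ is bijective for this $M$, and $H(M^\vee)$ has
no negative weights.

These motives generate $\M^{\rm eff}(K)^c$ (\S\,\ref{real}), so both properties hold
for all~$M$. This proves (i) and gives a functorial isomorphism
$H^1(|V_C|,C)\simeq H^1(V)_0\otimes_KC$.

As $V'$ runs through the affinoid neighbourhoods of $x$, the compact spaces $|V'_C|$
shrink to the fibre above $x$, which is a profinite set. Hence
$\varinjlim H^1(|V'_C|,C)=0$. As $H^1(V)$ has finite dimension, (ii) follows.
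\end{proof}

\section{Integration on smooth analytic spaces}
\subsection{Paths of weight $0$}
\subsubsection{The groupoid $\pi^0$}
Let $V$ be an affinoid and $\Vbar=V\otimes_K\Kbar$. It has finitely many connected
components. We write $a\sim b$ if $a,b\in V(\Kbar)$ lie in the same one.

By a {\it connection} we mean a vector bundle with integrable connection on $\Vbar$,
defined over some finite extension of~$K$. Connections form an abelian category. A
connection is {\it trivial} if it is generated by its horizontal sections, and has
{\it level $\leq n$} if it has a filtration with $n+1$ trivial graded pieces.
Subquotients of trivial connections are trivial. So having level $\leq n$ is inherited
by subquotients, sums and duals, and levels add under~$\otimes$.

Let $A=\Omega^\bullet(V)\otimes_K\Kbar$. Each $a\in V(\Kbar)$ gives an augmentation of
$A$. For $a\sim b$, put
$$P_{a,b}=H^0\big(\Kbar\otimes^L_{a,A,b}\Kbar\big),\qquad \pi_{a,b}(V)=\Spec P_{a,b}.$$
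By prop.\,\ref{bar}, the $\pi_{a,b}(V)$ form a groupoid which acts on the fibres of
connections of finite level.

Let $h(\Kbar)=\varinjlim_Lh({\rm Sp}\,L)$, where $L$ runs through the finite extensions
of $K$ in~$\Kbar$. Its realization is $\Kbar$, in weight~$0$. The augmentation $a$ is the
realization of a morphism $h(V)\otimes h(\Kbar)\to h(\Kbar)$ of commutative algebras in
$\M(K)$. Since $R_K$ is monoidal and commutes with colimits,
$$P_{a,b}=H^0\big(h(\Kbar)\otimes_{h(V)\otimes h(\Kbar)}h(\Kbar)\big).$$
Thus th.\,\ref{split} makes $P_{a,b}$ a graded $\Kbar$-algebra. The same holds for the
algebras $P_{a,b,c}$ of the appendix. The following maps are realizations of morphisms
of motives, and therefore respect the grading:

$\bullet$ the maps between these algebras which define the groupoid structure;

$\bullet$ the map $H^1(V)\otimes\Kbar\to P_{a,a}$ of prop.\,\ref{bar}\,(iii);

$\bullet$ the maps induced by morphisms of affinoids and by elements of $G_K$.

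\smallskip
The motives without negative weights are stable under colimits and include the $h(V')$,
for $V'$ affinoid, by prop.\,\ref{zero}\,(i). By the bar resolution, $P_{a,b}$ has no
negative weights. So the projection $P_{a,b}\to(P_{a,b})_0$ is a ring homomorphism, and
the
$$\pi^0_{a,b}(V):=\Spec\,(P_{a,b})_0$$
form a closed subgroupoid of $\pi(V)$, functorial in $V$ and stable under $G_K$. They
are nonempty, because $1\in(P_{a,b})_0$.

\subsubsection{Connections without monodromy}\label{free}
We say that a connection $E$ of finite level is {\it without monodromy} if
$\pi^0_{a,a}(V)$ acts trivially on $E_a$ for every $a\in V(\Kbar)$. Trivial connections
have this property, and it is inherited by subquotients, sums, duals, tensor products,
pull-backs and Galois conjugates.

Let $E$ be without monodromy and let $a\sim b$. Two points of $\pi^0_{a,b}(V)$ with values
in the same algebra differ by a point of $\pi^0_{a,a}(V)$, so they act in the same way
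on~$E$. Hence the matrix coefficients $m\in(P_{a,b})_0$ of the action satisfy
$m\otimes1=1\otimes m$, that is, they lie in~$\Kbar$. This defines an isomorphism
$$t_{a,b}:E_a\to E_b.$$
By construction $t_{b,c}\circ t_{a,b}=t_{a,c}$, and the $t_{a,b}$ are compatible with
horizontal maps, tensor products, pull-backs and the action of~$G_K$. For the connection
$\O$, they are the identity.

\begin{prop}\label{local}
Let $x\in|V|$ and $n\geq0$. There is an affinoid neighbourhood $V'$ of $x$ in $V$ such that
every connection of level $\leq n$ on $\Vbar$ is without monodromy on $\Vbar{}'$.
\end{prop}
\begin{proof}
By prop.\,\ref{zero}\,(ii), there are affinoid neighbourhoods
$V=V_0\supset V_1\supset\dots\supset V_n$ of $x$ such that each map
$H^1(V_i)_0\to H^1(V_{i+1})_0$ is zero. Let $E$ have level $\leq n$, let $a\in V_n(\Kbar)$,
and let $U_i$ be the image of $\pi^0_{a,a}(V_i)$ in ${\rm GL}(E_a)$. The group $U_0$ is
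unipotent, of class $\leq n$.

A homomorphism $\pi^0_{a,a}(V_i)\to{\bf G}_a$ is a primitive element of the Hopf algebra
$(P_{a,a})_0$ of~$V_i$. As there are no negative weights, this is a Hopf subalgebra of
$P_{a,a}$. By prop.\,\ref{bar}\,(iii), the element comes from $H^1(V_i)_0\otimes\Kbar$, so the
homomorphism is trivial on $\pi^0_{a,a}(V_{i+1})$.

Since $U_i/[U_i,U_i]$ is a vector group, we get $U_{i+1}\subset[U_i,U_i]$. Hence $U_n=1$,
and we can take $V'=V_n$.
\end{proof}

\subsection{The modules $S^n(V)$}
We now follow Besser's Tannakian description of Coleman functions~\cite{Bes}, with
$t_{a,b}$ in place of continuation along Frobenius.

For $b\in V(\Kbar)$, let $\O_b$ be the ring of germs at $b$ of analytic functions defined over
a finite extension of~$K$. If $E$ has finite level, every vector of $E_b$ is the value of a
unique horizontal germ. If $E$ is without monodromy, a {\it solution} of $E$ is a family
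$s=(s_b)_b$ of horizontal germs such that $s_b(b)=t_{a,b}(s_a(a))$ whenever $a\sim b$. Its
value can be prescribed freely at one point of each component.

Let $\Sbar^n(V)\subset\prod_b\O_b$ be the set of families $\ell(s):=(\ell(s_b))_b$, where $E$ is
without monodromy and of level $\leq n$, $s$ is a solution of $E$, and $\ell$ is a section
of~$E^\vee$. Direct sums, tensor products and the formula $d(\ell(s))=(\nabla\ell)(s)$ show
that $\Sbar^n(V)$ is a module over $\O(\Vbar)$ and that
\begin{equation}\label{formal}
\Sbar^0(V)=\O(\Vbar),\quad \Sbar^m(V)\,\Sbar^n(V)\subset\Sbar^{m+n}(V),\quad
d\Sbar^n(V)\subset\Sbar^n(V)\otimes\Omega^1.
\end{equation}
These modules are stable under pull-back and under $G_K$. The action of $G_K$ is discrete,
because $E$, $\ell$ and the finitely many values which determine $s$ are defined over a finite
extension. We put $S^n(V):=\Sbar^n(V)^{G_K}$. It is a submodule of $\prod_y\O_{V,y}$, and
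$\Sbar^n(V)=S^n(V)\otimes_K\Kbar$.

\begin{lemm}\label{red}
Let $s$ be a solution of $E$. There is a subconnection $E'\subset E$ such that $s$ is a
solution of $E'$ and such that, for every $b$, the map $\ell\mapsto\ell(s_b)\in\O_b$ is injective
on the sections of $E'^\vee$ over the component of~$b$.
\end{lemm}
\begin{proof}
We work on one component. Let $N_b\subset E^\vee$ be the kernel of $\ell\mapsto\ell(s_b)$. It is a
subconnection, since $s_b$ is horizontal. Its annihilator $N_b^\perp\subset E$ is a subconnection
containing~$s_b$. By naturality of $t_{b,c}$, it contains $s_c(c)$, and hence $s_c$, for every
$c\sim b$. Thus $N_b\subset N_c$, and by symmetry $N_b$ does not depend on~$b$. Take $E'=N_b^\perp$,
whose dual is $E^\vee/N_b$.
\end{proof}

\begin{prop}\label{rings}
{\rm (i)} If $f\in\Sbar^n(V)$ has germ $0$ at $b$, it vanishes on the component of~$b$.

{\rm (ii)} If $f\in S^n(V)$ and $df=0$, then $f\in\O(V)$.

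{\rm (iii)} If $\eta\in S^n(V)\otimes\Omega^1$ is closed, every $x\in|V|$ has an affinoid
neighbourhood $V'$ on which $\eta=df$, with $f\in S^{n+1}(V')$.

{\rm (iv)} The $\O(\Vbar)$-module $\Sbar^{n+1}(V)$ is generated by its elements $f$ such that
$df\in\Sbar^n(V)\otimes\Omega^1$.
\end{prop}
\begin{proof}
Point (i) follows from lemma~\ref{red}. For (ii), apply (i) to $f-f_b(b)$: the function $f$ is
constant on each component, so it lies in $\O(\Vbar)^{G_K}=\O(V)$.

For (iii), write $\eta=\lambda(s)$, where $\lambda\in E^\vee\otimes\Omega^1$ and $E$ has level
$\leq n$. We may assume that $E=E'$ in lemma~\ref{red}. Since $(\nabla\lambda)(s)=d\eta=0$ and
$\Omega^2$ is projective, we get $\nabla\lambda=0$. So the formula
$$\nabla(g,e)=(dg-\lambda(e),\nabla e)$$
defines an integrable connection on $\tilde E=\O\oplus E$. It is an extension of $E$ by $\O$, of
level $\leq n+1$. By prop.\,\ref{local}, it is without monodromy on some~$V'$.

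Lift the value of $s$ to $\tilde E$ at one point of each component of $\Vbar{}'$. The resulting
solution maps to $s$, so it has the form $(f,s)$, with $f\in\Sbar^{n+1}(V')$ and
$df=\lambda(s)=\eta$. It remains to replace $f$ by the average of its finitely many conjugates.

For (iv), let $s$ be a solution of $E$, of level $\leq n+1$. Let $E_0\subset E$ be trivial, with
$E/E_0$ of level $\leq n$. Lift horizontal generators of $E_0^\vee$ to sections $\ell_i$
of~$E^\vee$. Then $E^\vee$ is generated by the $\ell_i$ and $(E/E_0)^\vee$, and $\nabla$ sends all of
these into $(E/E_0)^\vee\otimes\Omega^1$. Evaluating on $s$ gives the result.
\end{proof}

\subsection{The sheaves $\Sc_X$}\label{sheaves}
As a smooth space $X$ has no boundary, each of its points has a basis of neighbourhoods formed by
dagger affinoids $V$, the functions on $V$ being the analytic functions defined near $|V|$
in~$X$. A morphism of smooth spaces which sends $|V'|$ into $|V|$ induces a morphism $V'\to V$.

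\begin{proof}[Proof of th.\,\ref{main}]
For $U$ \'etale over $X$, let $\Sc_X^n(U)$ be the set of $f\in\N_X(U)$ with the following property:
every point of $U$ has an \'etale neighbourhood $(U',x')$, and $x'$ has an affinoid neighbourhood $V$
in $U'$, such that $f_{|V}\in S^n(V)$. This is a local condition. It is stable under pull-back, because
the $S^n(V)$ are. So it defines a subsheaf, which satisfies~(e). An element of $S^n(V)$ gives a section
of $\Sc^n$ over the interior of~$V$.

Property (a) follows from~(\ref{formal}) and \'etale descent for $\O_X$. Properties (b), (c) and (d)
follow from (ii), (iii) and (iv) of prop.\,\ref{rings}; for (d), note that finite extensions of $K$ give
\'etale coverings.

For (f), a rigid point has affinoid neighbourhoods which are polydiscs over a finite extension of~$K$.
On these, connections of finite level are trivial, so that $S^n=S^0$. This gives the first assertion.
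For the second, take $V$ connected in the definition of $\Sc^n_X(U)$. Then $G_K$ permutes the components
of $\Vbar$ transitively. By prop.\,\ref{rings}\,(i), and since \'etale maps are open, $U$ is covered by
open sets on each of which the germs of $f$ are all zero or all nonzero. Rigid points are dense, so two
such sets of different kinds are disjoint. As $U$ is connected, only one kind occurs.
\end{proof}

\begin{proof}[Proof of cor.\,\ref{paths}]
Let ${\bf L}(E)$ be the sheaf on $|X|$ of horizontal sections of $E\otimes\Sc_X$. By
prop.\,\ref{local}, each point has a connected affinoid neighbourhood $V$ on which $E$ is without
monodromy. A basis of solutions of $E$ is then a basis of $E\otimes\Sc_X$ over the interior of $V$, the
dual basis being given by solutions of~$E^\vee$. By (b), ${\bf L}(E)$ is a local system of $K$-vector
spaces, and evaluation identifies its stalk at $a\in X(K)$ with~$E_a$. Its formation commutes with tensor
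products and pull-backs. We take for $T_\gamma$ the transport of ${\bf L}(E)$ along~$\gamma$.
\end{proof}

\begin{rema}
If $\omega$ is a closed $1$-form, the connection $\nabla(g,e)=(dg-e\omega,de)$ on $\O^2$ defines
$\int_\gamma\omega$ by $T_\gamma(0,1)=(\int_\gamma\omega,1)$. This number depends only on the homotopy class
of $\gamma$, is additive in $\gamma$, and equals $f(b)-f(a)$ if $\omega=df$ with $f$ analytic. Larger
triangular connections give the iterated integrals.
\end{rema}

\subsection{Forms of degree $2$}
\begin{prop}\label{two}
Suppose that $K$ is algebraically closed, with residue field~$\C$. There is a smooth surface $X$ on which
the de Rham complex $\Sc_X\otimes\Omega^\bullet_X$ is not exact in degree~$2$.
\end{prop}
\begin{proof}
Fix a field of representatives $\C\subset\O_K$. Let $Y\subset{\bf P}^3_\C$ be a very general quintic
surface and let $\omega\neq0$ be a regular $2$-form on~$Y$. The primitive part $\Pi$ of $H^2(Y,\Q)$ has
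Hodge group ${\rm SO}(\Pi)$, and $h^{2,0}=4$. So $\Pi$ is irreducible, and the Lie algebra of its Hodge
group has a component of type $(2,-2)$. As observed by Deligne~\cite[\S\,7]{De}, $\Pi$ is then not in the
Tannakian category generated by the $H^1$ of abelian varieties.

Let $X=Y_K^{\rm an}$ and let $x\in|X|$ be the point reducing to the generic point of~$Y$. Suppose that
$\omega=d\eta$, with $\eta$ a section of $\Sc_X\otimes\Omega^1$ on an \'etale neighbourhood of~$x$.

The completed residue field of $x$ has divisible value group and residue field $\C(Y)$, so its finite
extensions are unramified. By~\cite[th.\,3.4.1]{Be93}, our \'etale neighbourhood is therefore, as a germ,
that of $U_K^{\rm an}$ at the analogous point, for some connected affine $U$ \'etale over~$Y$. This point is
the intersection of the tubes of the nonempty affine open subsets of $U$, and these tubes are compact.
After shrinking $U$, we may thus assume that $\eta\in S^n(V)\otimes\Omega^1$, where $V$ is the tube of~$U$.
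We saw in the proof of prop.\,\ref{exact} that $\Omega^\bullet(U)\otimes_\C K\to\Omega^\bullet(V)$ is a
quasi-isomorphism.

By lemma~\ref{red}, the function $1$ and the coefficients of $\eta$ lie in a connection
$E^\vee\subset S^n(V)$ of finite level. The class of $\omega$ dies in $H^2_{\rm dR}(V,E^\vee)$, so it comes
from $H^1_{\rm dR}(V,E^\vee/\O)$. Hence it lies in $J\otimes K$, where $J\subset H^2(U,\Q)$ is the image of
the $H^2$ of the pro-unipotent completion of $\pi_1(U(\C))$.

By Morgan~\cite{Mo}, $J$ is a mixed Hodge substructure whose graded pieces are subquotients of sums of
tensor powers of $\gr^WH^1(U,\Q)$. They belong to the category generated by abelian varieties. On the other
hand, $\omega$ is nonzero in $H^2(U,\C)$, since it is regular on a smooth compactification of~$U$. As $\Pi$ is
irreducible, it embeds in $J$, a contradiction.
\end{proof}

\appendix
\section{The groupoid of paths of a differential graded algebra}
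We prove here what we need about the bar construction. It is classical, and goes back to Chen
(see~\cite{Ha}).

Let $F$ be a field of characteristic~$0$. Let $A$ be a commutative differential graded $F$-algebra, in
degrees $\geq0$, such that $H^0(A)$ is a finite product of copies of~$F$. For an augmentation $a:A\to F$,
let $F_a$ be the corresponding $A$-algebra. Write $a\sim b$ if $a$ and $b$ agree on $H^0(A)$. For
$a_0\sim\dots\sim a_r$, put
$$P_{a_0,\dots,a_r}=H^0\big(F_{a_0}\otimes^L_A\cdots\otimes^L_AF_{a_r}\big).$$

\begin{prop}\label{bar}
{\rm (i)} We have $P_{a,b}\neq0$ and $P_{a,b}\otimes_FP_{b,c}\simeq P_{a,b,c}$. The maps
$P_{a,c}\to P_{a,b,c}$ make the $\Spec P_{a,b}$ a groupoid.

{\rm (ii)} This groupoid acts on the fibres of unipotent connections over $A$, compatibly with horizontal
maps, tensor products and change of~$A$. It acts trivially on the unit connection.

{\rm (iii)} Let $I$ be the kernel of $a$. The homotopy pushout of $F_a\leftarrow A\to F_a$ in complexes is
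$F\oplus I[1]$, and it maps to the homotopy pushout in algebras. The induced map
$H^1(A)=H^1(I)\to P_{a,a}$ has as its image the space of primitive elements.
\end{prop}
\begin{proof}
Replacing $A$ by a factor, we may assume $H^0(A)=F$. Let $A'\subset A$ be the subalgebra with $A'^0=F$, with
$A'^1$ a complement of $dA^0$ in $A^1$, and with $A'^j=A^j$ for $j\geq2$. The inclusion is a
quasi-isomorphism, and $A'$ has a single augmentation. So $F_a\otimes^L_AF_b$ is computed by the reduced bar
complex
$$\bigoplus\nolimits_{r\geq0}(A'^{>0}[1])^{\otimes r},$$
which lives in degrees $\geq0$ and has $F$ as a direct summand.

The K\"unneth formula then gives
$P_{a_0,\dots,a_r}\simeq P_{a_0,a_1}\otimes\cdots\otimes P_{a_{r-1},a_r}$. These algebras are symmetric in
their indices, so their spectra form the nerve of a groupoid. This proves~(i).

Let $E$ be a unipotent connection. Its de Rham complex ${\rm DR}(E)=E\otimes_{A^0}A$ is a successive extension
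of copies of $A$, so ${\rm DR}(E)\otimes^L_AF_a=E_a$. For each $i$ we get an isomorphism
$$E_{a_i}\otimes_FP_{a_0,\dots,a_r}\simeq
H^0\big({\rm DR}(E)\otimes^L_AF_{a_0}\otimes^L_A\cdots\otimes^L_AF_{a_r}\big).$$
For $r=1$, comparing $i=0$ and $i=1$ gives the action. The case $r=2$ shows that it respects composition. The
construction is natural in $E$ and $A$, and ${\rm DR}$ is monoidal, whence~(ii).

Finally, $P_{a,a}$ is the space of closed elements of $\oplus_r(A'^1)^{\otimes r}$, with the shuffle product
and the deconcatenation coproduct. Its primitive elements are thus the closed words of length~$1$, which form
a copy of $H^1(A)$. The map from $F\oplus I[1]$ is the inclusion of the words of length $\leq1$ in the bar
complex. This proves~(iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ay15} J.~Ayoub, {\it Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).
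\bibitem{Ay23} J.~Ayoub, {\it Weil cohomology theories and their motivic Hopf algebroids}, arXiv:2312.11906.
\bibitem{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, {\it The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).
\bibitem{Be93} V.~Berkovich, {\it \'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{Be99} V.~Berkovich, {\it Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999).
\bibitem{Be07} V.~Berkovich, {\it Integration of one-forms on $p$-adic analytic spaces}, Ann. of Math. Studies 162, Princeton, 2007.
\bibitem{Be13} V.~Berkovich, {\it Integration of one-forms on $p$-adic analytic spaces}, lecture notes, St.~John, 2013, on the author's web page.
\bibitem{Bes} A.~Besser, {\it Coleman integration using the Tannakian formalism}, Math. Ann. 322 (2002).
\bibitem{BGV} F.~Binda, M.~Gallauer, A.~Vezzani, {\it Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.
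\bibitem{Bo} M.~Bondarko, {\it Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory 6 (2010).
\bibitem{Cao} K.~Cao, {\it A weight structure on rigid analytic motives over a field}, arXiv:2509.16683.
\bibitem{CH} J.~Cirici, G.~Horel, {\it Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'ENS 53 (2020).
\bibitem{CD} D.-C.~Cisinski, F.~D\'eglise, {\it Triangulated categories of mixed motives}, Springer, 2019.
\bibitem{Co} R.~Coleman, {\it Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. 69 (1982).
\bibitem{CdS} R.~Coleman, E.~de Shalit, {\it $p$-adic regulators on curves and special values of $p$-adic $L$-functions}, Invent. Math. 93 (1988).
\bibitem{De} P.~Deligne, {\it La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem{GK} E.~Grosse-Kl\"onne, {\it Rigid analytic spaces with overconvergent structure sheaf}, J. reine angew. Math. 519 (2000).
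\bibitem{Ha} R.~Hain, {\it The de Rham homotopy theory of complex algebraic varieties I}, K-Theory 1 (1987).
\bibitem{He} D.~H\'ebert, {\it Structure de poids \`a la Bondarko sur les motifs de Beilinson}, Compos. Math. 147 (2011).
\bibitem{KL} E.~Katz, D.~Litt, {\it $p$-adic iterated integration on semistable curves}, arXiv:2202.05340.
\bibitem{KM} N.~Katz, W.~Messing, {\it Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem{LBV} A.-C.~Le Bras, A.~Vezzani, {\it The de Rham--Fargues--Fontaine cohomology}, Algebra Number Theory 17 (2023).
\bibitem{Mo} J.~Morgan, {\it The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978).
\bibitem{PZ} A.~Petrov, B.~Zavyalov, {\it Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}, arXiv:2607.14517.
\bibitem{Sa} N.~Saavedra Rivano, {\it Cat\'egories tannakiennes}, Lecture Notes in Math. 265, Springer, 1972.
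\bibitem{Ve18} A.~Vezzani, {\it The Monsky--Washnitzer and the overconvergent realizations}, Int. Math. Res. Not. (2018).
\bibitem{Ve19} A.~Vezzani, {\it The Berkovich realization for rigid analytic motives}, J. Algebra 527 (2019).
\bibitem{Vo} V.~Vologodsky, {\it Hodge structure on the fundamental group and its application to $p$-adic integration}, Mosc. Math. J. 3 (2003).
\end{thebibliography}
\end{document}
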